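# Logarithmic Sobolev inequalities for bridges on positively curved manifolds, and the spectral gap on loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed simply connected manifold of positive Ricci curvature, the Brownian bridge satisfies a logarithmic Sobolev inequality on path space, with no potential term. In particular the Ornstein–Uhlenbeck operator on the loop space of a sphere has a spectral gap. The same holds for the bridges of a diffusion with any smooth drift, uniformly in the endpoints, and the Ricci curvature need only be positive on average along geodesics. We also settle the problem for Gross's Dirichlet form on the loop group of a compact simply connected Lie group: it has a spectral gap, but it satisfies no logarithmic Sobolev inequality.

## 1. Introduction

Conforti and Léonard [CL] showed that the bridges of a random walk are determined by its reciprocal characteristics, as Clark [Cl] had done for diffusions. They asked when the fluctuations of a bridge can be controlled at non-asymptotic time scales. Conforti [Co] gave answers for one-time marginals. Conforti and von Renesse [CR] proved a logarithmic Sobolev inequality for bridges of gradient diffusions in $\mathbb R^d$, under a convexity condition on the characteristic.

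We treat diffusions on compact manifolds, where no such convexity is available. There the question was open even for Brownian motion. It is the spectral gap problem on loop space, which goes back to Gross [G1].

### Setting

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and fix $T>0$. Write $P^x$ for the Wiener measure with generator $\frac12\Delta$, and $P^{xy}$ for its bridge on $[0,T]$. Let $X$ be the canonical process, $(\mathcal F_t)$ its filtration, $U_t:\mathbb R^d\to T_{X_t}M$ the stochastic parallel frame, and $b=\int U^{-1}\circ dX$.

For a smooth time-dependent vector field $Z$, put $\alpha=Z^\flat$, $V=\frac12(|Z|^2+\operatorname{div}Z)$ and
$$G_t=\int_0^t\alpha_s(\circ dX_s)-\int_0^tV_s(X_s)\,ds.$$
By Girsanov's theorem, the bridges of the diffusion with generator $\frac12\Delta+Z$ are
$$\mu^{xy}=\varrho\,P^{xy},\qquad \varrho=e^{G_T}/E^{xy}e^{G_T}.$$
Their mixtures form the *reciprocal class*. Its *characteristics* are the forms $\mathsf B=\mathrm d\alpha$ and $\mathsf E=\partial_t\alpha+\mathrm dV$, the analogues of the closed walk and arc characteristics of [CL].

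A *cylinder function* is $F=f(X_{s_1},\dots,X_{s_n})$ with $f$ smooth and $0<s_i<T$. Let $\mathbb H_0$ be the space of $\mathbb R^d$-valued paths with $h_0=h_T=0$ and $\int|h'|^2<\infty$. Define $\dot DF$ by
$$D_hF=\sum_i\langle\nabla_if,U_{s_i}h_{s_i}\rangle=\int_0^T\langle\dot D_tF,h'_t\rangle\,dt\quad(h\in\mathbb H_0),\qquad\int_0^T\dot D_tF\,dt=0.$$
Put $|DF|^2=\int_0^T|\dot D_tF|^2dt$. The Ornstein–Uhlenbeck form of $\mu=\mu^{xy}$ is $\mathcal E(F)=E_\mu|DF|^2$.

### Previous results

- Gross proved a logarithmic Sobolev inequality on loop groups with an added unbounded potential [G1], and ergodicity [G2]. Aida [A1] and Gong–Ma [GM] obtained inequalities with potentials on compact manifolds. Driver–Lohrenz [DL] needed no potential, but used the heat kernel measure instead of the bridge.
- Aida proved a weak spectral gap property when $M$ is simply connected [A2]. Eberle proved local Poincaré inequalities [E2]. He also constructed a metric on a sphere whose loop space has no spectral gap [E1].
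- Spectral gaps are known over hyperbolic space [CLW1] and some other manifolds with a pole [A3].
- For simply connected $M$ with $\mathrm{Ric}>0$, the best result was the weak Poincaré inequality of Chen, Li and Wu [CLW2] for Brownian loops: $\operatorname{Var}F\le s^{-\epsilon}\mathcal E(F)+s\|F\|_\infty^2$ for each $\epsilon>0$ and all small $s$.

Aida wrote in [A3] that "there are no examples of loop spaces over simply connected compact Riemannian manifold for which the spectral gap exists". To my knowledge none has been found since. The recent paper [A4] concerns Dirichlet eigenvalues on subdomains.

### New results

Our curvature hypothesis is the following.

**(P)** There is $L>0$ such that $\int_0^L\mathrm{Ric}(\dot\gamma,\dot\gamma)\,dt>0$ for every unit-speed geodesic $\gamma$.

It holds whenever $\mathrm{Ric}>0$.

**Theorem 1.** *Assume (P). There is $C=C(M,T,Z)$ such that the following hold for all $x,y\in M$ and all cylinder functions $F$.*

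*(a) $\operatorname{Ent}_{\mu^{xy}}(F^2)\le C\,\mathcal E(F)+C\,E_{\mu^{xy}}F^2$.*

*(b) If $M$ is simply connected, then*
$$\operatorname{Ent}_{\mu^{xy}}(F^2)\le C\,\mathcal E(F),\qquad\text{and hence}\qquad\operatorname{Var}_{\mu^{xy}}F\le\tfrac C2\,\mathcal E(F).$$

Simple connectivity is necessary in (b), since indicators of homotopy classes have zero energy. Hypothesis (P) cannot be replaced by nonnegative sectional curvature (Example 6.3). The constant in (b) comes from a compactness argument and is not explicit.

Part (b) answers the question of [CL] in this setting with no condition on the characteristics. By Herbst's argument, every bridge satisfies $\mu^{xy}(F\ge EF+r)\le e^{-r^2/C}$ when $|DF|\le1$.

It also bounds the distance to the reciprocal class $\mathcal R$. Let $P\in\mathcal R$, let $F$ depend smoothly on the endpoints too, and suppose $E_PF^2=1$. Applying (b) to each bridge gives
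$$\inf_{P'\in\mathcal R}H(F^2P\,|\,P')\le C\,E_P|DF|^2,$$
where $H$ is relative entropy.

Gross used a different gradient. Let $\mathsf K$ be a nontrivial compact, connected, simply connected Lie group with a bi-invariant metric, and let $\mu$ be the Brownian loop measure at the identity. Put $\partial_hF=\frac d{d\epsilon}\big|_0F(Xe^{\epsilon h})$ for Lie-algebra-valued $h\in\mathbb H_0$, and $\mathcal G(F)=E_\mu|\partial F|^2_{\mathbb H_0}$.

**Theorem 2.** *(a) There is $C$ such that $\operatorname{Var}_\mu F\le C\,\mathcal G(F)$ for all cylinder functions $F$.*

*(b) There is no $C$ such that $\operatorname{Ent}_\mu(F^2)\le C\,\mathcal G(F)+C\,E_\mu F^2$ for all cylinder functions $F$.*

Thus Gross's potential cannot be removed. Since $\mathsf K$ has positive Ricci curvature, the same measure does satisfy a logarithmic Sobolev inequality for the Levi-Civita gradient.

### Idea of the proof

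Under $F^2\mu$ the path has a velocity $u$, which obeys a Newton law up to an error controlled by $\mathcal E(F)$ (§3). A second integration by parts, traced over a parallel frame, produces $\mathrm{Ric}(u,u)$ with a favourable sign, as in the Bonnet–Myers theorem. This bounds the kinetic energy on every dyadic time scale (§4), and then the entropy (§5). Simple connectivity removes the defect (§6). Section 7 proves Theorem 2.

## 2. Preliminaries

In §§2–6, constants $C,c>0$ and those implicit in $O(\cdot)$ depend only on $M,T,Z$, unless a subscript says otherwise. Tensors along the path are read in the frame $U_t$. We write $\sigma_t=T-t$.

**Heat kernel.** For $0<\sigma\le T$ and $r=\operatorname{dist}(z,y)$ one has ([H, Ch. 5], [LY])
$$c\sigma^{-d/2}e^{-r^2/2\sigma}\le p_\sigma(z,y)\le C\sigma^{-d/2}e^{-cr^2/\sigma},\qquad|\nabla\log p_\sigma(z,y)|\le C\Big(\frac r\sigma+\frac1{\sqrt\sigma}\Big).\tag{2.1}$$
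Under $P^{xy}$, $b$ is a Brownian motion with drift $v_t=U_t^{-1}\nabla\log p_{\sigma_t}(X_t,y)$. By (2.1), $\sqrt{\sigma_t}\,|v_t|$ has Gaussian tails uniformly in $t,x,y$. By Minkowski's inequality, so does $\int_0^T|v_t|dt$. Hence $\varrho$ and $1/\varrho$ are bounded in every $L^p(P^{xy})$, $p<\infty$, uniformly in $x,y$.

**Calculus.** We use the Bismut–Driver calculus ([D], [H, Ch. 8]). Let $h$ be smooth and compactly supported in $(0,T)$. Then $D_h$ extends to smooth functions $\Phi$ of the frames $U_t$ and of Stratonovich and time integrals along them, provided $\Phi$ and its derivatives have all moments. It is computed by the classical rules
$$D_hX=Uh,\quad\nabla_hU=Uq^h,\quad D_hb=h-\int q^h\circ db,\qquad q^h_t=\int_0^tR_s(\circ db_s,h_s).$$
Here $q^h$ is skew-symmetric, and the sign convention is $\sum_iR(\cdot,e_i)e_i=\mathrm{Ric}$. One has
$$E^x[D_h\Phi]=E^x\Big[\Phi\int\langle h'+\tfrac12\mathrm{Ric}\,h,db\rangle\Big].\tag{2.2}$$
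This is the derivative at $\epsilon=0$ of Girsanov's formula for $\int e^{-\epsilon q^h}db+\epsilon\int(h'+\frac12\mathrm{Ric}\,h)dt$.

The next lemma is a manifold version of the duality formula of Rœlly and Thieullen [RT].

**Lemma 2.1.** *Let $\Phi$ be as above and $\mathcal F_{t^*}$-measurable for some $t^*<T$. Let $h$ vanish on $[0,s]$, and let $\zeta$ be bounded and $\mathcal F_s$-measurable. Then $E_\mu[\zeta D_h\Phi]=E_\mu[\zeta\Phi\,\delta(h)]$, where*
$$\delta(h)=\int\langle h'+\tfrac12\mathrm{Ric}\,h,db\rangle-\int\mathsf B(Uh,\circ dX)+\int\mathsf E(Uh)\,dt.$$

*Proof.* Take $t^*$ beyond the support of $h$. By the Markov property, $\mu=e^{G_{t^*}}\psi(X_{t^*})P^x$ on $\mathcal F_{t^*}$, with $\psi$ bounded. Also
$$D_hG_{t^*}=\int\mathsf B(Uh,\circ dX)-\int\mathsf E(Uh)dt.$$
If $\psi$ is smooth and $\zeta$ is a cylinder function, $D_h$ annihilates both $\psi(X_{t^*})$ and $\zeta$, and (2.2) gives the claim. Bounded approximation gives the general case. ∎

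We abbreviate
$$\delta(h)=\int\langle h'+Ah,db\rangle+\int\langle\mathbf c,h\rangle\,dt,$$
where the matrix $A$ and the vector $\mathbf c$ come from smooth tensor fields on $[0,T]\times M$.

**Lemma 2.2.** *Let $\varphi$ be smooth and compactly supported in the interior of an interval $J$, with $0\le\varphi\le1$ and $|\varphi'|\le20/\tau$, where $\tau\le T$. Put $Q_t=\int_0^t\varphi\,\mathrm{Ric}\circ db$. Then*
$$\Theta:=\sum_iD_{\varphi e_i}\delta(\varphi e_i)=\int_J\langle\varphi'Q+\varphi AQ+O(1),db\rangle+\int_JO(\tau^{-2}+|Q|)\,dt,$$
*with adapted integrands.*

*Proof.* Writing $\delta(h)$ in Stratonovich form only replaces $\mathbf c$ by another smooth field $\tilde{\mathbf c}$. The rules above give
$$\begin{aligned}D_h\delta(h)={}&\int\langle q^hh'+Aq^hh+(\nabla_hA)h,\circ db\rangle\\&+\int\big(|h'|^2+\langle Ah,h'\rangle+\langle\nabla_h\tilde{\mathbf c},h\rangle+\langle\tilde{\mathbf c},q^hh\rangle\big)dt.\end{aligned}$$
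Sum over $h=\varphi e_i$, using $\sum_iq^{\varphi e_i}e_i=Q$. The Itô correction is $O(\tau^{-1}+|Q|)\,dt$. ∎

## 3. Newton's law

In §§3–5, $F$ is a strictly positive cylinder function with $E_\mu F^2=1$. Put
$$\nu=F^2\mu,\qquad I=\mathcal E(F),\qquad\bar I=1+I.$$
The symbols $E$, $E_t$ and $\|\cdot\|$ denote expectation, conditional expectation given $\mathcal F_t$, and the $L^2$ norm, all under $\nu$.

For $t<T$, $\nu$ is equivalent to $P^x$ on $\mathcal F_t$. Hence $db=dW+u\,dt$, with $W$ a $\nu$-Brownian motion and $u$ adapted. By Föllmer's formula [F], the entropy of $\nu$ relative to $P^{xy}$ on $\mathcal F_t$ is
$$H_t=\frac12\int_0^t\|u_s\|^2ds-E\log p_{\sigma_t}(X_t,y)+\log p_T(x,y).\tag{3.1}$$
Since $H_t\le H(\nu|P^{xy})<\infty$, (2.1) gives the a priori bound
$$\int_0^t\|u_s\|^2ds\le C_F\big(1+\log(T/\sigma_t)\big).\tag{3.2}$$
Define
$$a_t=E_t[2\dot D_tF/F],\qquad\kappa_t=A_t^*u_t+\mathbf c_t.$$
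Then $\|a_t\|^2\le4E_\mu|\dot D_tF|^2$ and $|\kappa|\le C(1+|u|)$.

**Lemma 3.1.** *There is a square-integrable $\nu$-martingale $(N_t)_{t<T}$ such that, after changing $u$ on a null set of times,*
$$u_t=a_t+m_t,\qquad m_t=N_t+\int_0^t\kappa_s\,ds.$$

*Proof.* Put $n_t=u_t-a_t-\int_0^t\kappa$. Lemma 2.1 with $\Phi=F^2$ says that $E[\zeta\int\langle h',n\rangle dt]=0$ for $h$ supported in $(s,T)$ and bounded $\mathcal F_s$-measurable $\zeta$. So $E_sn_t$ equals a fixed variable $N_s$ for almost every $t>s$. The tower property makes $N$ a martingale.

For almost every $t$, we have $E_sn_t=E_sN_t$ for all rational $s<t$. Let $s\uparrow t$ and use $\mathcal F_{t-}=\mathcal F_t$. ∎

## 4. A stochastic Bonnet–Myers estimate

For $k\ge0$ put $\tau_k=2^{-k}T$, $t_k=T-\tau_k$, $J_k=[t_k,t_{k+1})$, and
$$\mathcal K_k=\int_{J_k}\|u_t\|^2dt,\qquad I_k=E_\mu\int_{J_k}|\dot D_tF|^2dt.$$
With $\theta=2/3$, define the localized energies
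$$\mathcal E_k(F)=\sum_{j\ge0}(\theta^{|k-j|}+\theta^k)\,I_j.$$
They satisfy $\sum_k\mathcal E_k\le8\mathcal E$ and $\mathcal E_{k+1}+I_{k+1}\le C\mathcal E_k$.

**Proposition 4.1.** *Under (P), $\mathcal K_k\le C(1+\mathcal E_k(F))$ for all $k\ge0$.*

For $k\ge2$ let $J^*=\bigcup_{|j-k|\le2}J_j$. Let $\mathcal K^*_k$ and $I^*_k$ be the corresponding sums of five terms, and put
$$\Xi_k=\frac{1+I^*_k}{\tau_k}+\tau_k\mathcal K^*_k.$$
We drop the index $k$ from $\tau,\mathcal K^*,I^*,\Xi$ in the next two proofs.

**Lemma 4.2.** *Let $\varphi$ be as in Lemma 2.2, with $J=J^*$ and $\tau=\tau_k$. Then*
$$\frac14\Big\|\int\varphi'N\,dt\Big\|^2+E\int\varphi^2\langle\mathrm{Ric}\,u,u\rangle\,dt\le C\,\Xi_k.\tag{4.1}$$

*Proof.* Let $\delta_i=\delta(\varphi e_i)$ and $\boldsymbol\delta=(\delta_i)_i$. Lemma 2.1 with $\Phi=F^2\delta_i$ gives
$$\|\boldsymbol\delta\|^2=E\Theta+2\sum_iE_\mu[F\delta_iD_{\varphi e_i}F].$$
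Since $\int\varphi'^2\le C/\tau$, it follows that $\frac12\|\boldsymbol\delta\|^2\le E\Theta+CI^*/\tau$.

Substitute $db=dW+u\,dt$ and Lemma 3.1 into $\boldsymbol\delta$. The terms containing $\kappa$ cancel after an integration by parts in time, leaving
$$\boldsymbol\delta=\int\varphi'N\,dt+\int\varphi'a\,dt+\int(\varphi'+\varphi A^*)\,dW.$$
The last two terms have squared norm at most $C(1+I^*)/\tau$. It therefore suffices to show that
$$E\Theta=-E\int\varphi^2\langle\mathrm{Ric}\,u,u\rangle dt+O(\Xi).$$

Write $Q_t=Q^0_t+\int_0^t\varphi\,\mathrm{Ric}\,u\,ds$. Then
$$\|Q^0_t\|\le C\sqrt\tau,\qquad\|Q_t\|\le C\sqrt{\tau(1+\mathcal K^*)},\qquad\int_{J^*}\|u\|\,dt\le C\sqrt{\tau\mathcal K^*}.$$
In Lemma 2.2 the $dW$ integrals have mean zero. The term $\int\varphi'\langle Q^0,u\rangle dt$ contributes $O(\sqrt{\mathcal K^*})$. The terms that do not involve $\varphi'Q$ contribute $O(\tau^{-1}+\tau\mathcal K^*)$. Both are $O(\Xi)$. What remains is
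$$E\iint_{s<t}\varphi_s\varphi'_t\,\langle\mathrm{Ric}_su_s,E_su_t\rangle\,ds\,dt.$$
By Lemma 3.1, $E_su_t=u_s+E_s[a_t-a_s+\int_s^t\kappa]$. Since $\int_s^T\varphi'=-\varphi_s$, the first summand gives exactly $-E\int\varphi^2\langle\mathrm{Ric}\,u,u\rangle dt$. By Cauchy–Schwarz, the second gives
$$O\big(\sqrt{\mathcal K^*I^*}+\tau(1+\mathcal K^*)\big)=O(\Xi).\qquad∎$$

**Lemma 4.3.** *Under (P),*
$$\mathcal K_k\le\theta\,\mathcal K_{k-1}+C(1+I_k^*+\tau_k\mathcal K_k^*)\qquad(k\ge2),\tag{4.2}$$
$$\mathcal K_k\le C\,\Xi_k\qquad(k\ge2),\tag{4.3}$$
$$\mathcal K_{k-1}\le C(\bar I+\mathcal K_k)\qquad(k\ge1).\tag{4.4}$$

*Proof.* Put $J'=J_{k-1}\cup J_k\cup J_{k+1}$, $\bar m=m_{t_{k-1}}$ and $\Omega=\int_{J'}\|u_t-\bar m\|^2dt$.

*Proof of (4.2).* Take $\varphi=1$ on $J'$. For $s<t$ in $J'$, the orthogonal projection $E_t-E_s$ maps $\int\varphi'N$ to $N_s-N_t$. So (4.1) gives $\|N_t-N_s\|^2\le C(\Xi+\mathcal K^*)$. With Lemma 3.1 this yields
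$$\Omega\le C(1+I^*+\tau\mathcal K^*)\le C\,\Xi.$$
By the triangle inequality and $|J_{k-1}|=2|J_k|$,
$$\sqrt{\mathcal K_k}\le\sqrt{|J_k|}\,\|\bar m\|+\sqrt\Omega\le\sqrt{\mathcal K_{k-1}/2}+2\sqrt\Omega.\tag{4.5}$$
Squaring gives (4.2).

*Proof of (4.3).* On the unit tangent bundle define the smooth function
$$w(\dot\gamma_0)=\int_0^L(1-s/L)\,\mathrm{Ric}(\dot\gamma_s,\dot\gamma_s)\,ds.$$
Let $\mathsf X$ generate the geodesic flow. By (P) and compactness,
$$\mathrm{Ric}(\dot\gamma_0,\dot\gamma_0)+\mathsf Xw(\dot\gamma_0)=\frac1L\int_0^L\mathrm{Ric}(\dot\gamma_s,\dot\gamma_s)\,ds\ge\rho>0.$$
Let $\mathbf n=\bar m/|\bar m|$, or $\mathbf n=e_1$ if $\bar m=0$. For $t\ge t_{k-1}$, Itô's formula gives
$$d\,w(U_t\mathbf n)=\langle g_t,db_t\rangle+O(1)\,dt,$$
with $g$ bounded and $\langle g_t,\mathbf n\rangle=\mathsf Xw(U_t\mathbf n)$. In particular,
$$\rho|\bar m|^2\le\langle\mathrm{Ric}_t\bar m,\bar m\rangle+|\bar m|\langle g_t,\bar m\rangle.\tag{4.6}$$

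Now take $\varphi$ supported in $J'$ and equal to $1$ on $J_k$. Integration by parts in time gives $\int\varphi^2\,d\,w(U_t\mathbf n)=O(1)$. Hence
$$E\Big[|\bar m|\int\varphi^2\langle g,u\rangle dt\Big]=O(\|\bar m\|).$$
Integrate (4.6) against $\varphi^2dt\,d\nu$, replace $\bar m$ by $u_t$ inside the inner products, and use (4.1). This gives
$$\rho\,\frac\tau2\,\|\bar m\|^2\le C\,\Xi+C\|\bar m\|\big(1+\sqrt{\tau\Omega}\big)+C\,\Omega.$$
By Young's inequality, $\tau\|\bar m\|^2\le C\Xi$. The first inequality in (4.5) now gives (4.3).

*Proof of (4.4).* For $s\le t$ we have $m_s=E_s[m_t-\int_s^t\kappa]$, and $\|\kappa\|\le C(1+\|a\|+\|m\|)$. Gronwall's lemma gives $\|m_s\|^2\le C(\bar I+\|m_t\|^2)$. Integrate over $s\in J_{k-1}$ and average over $t\in J_k$. ∎

*Proof of Proposition 4.1.* By (4.4), $\mathcal K_k^*\le C(\bar I+\mathcal K_{k+2})$. So by (4.3), the numbers $x_k=2^{-k}\mathcal K_k$ satisfy
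$$x_k\le C\bar I+C2^{-k}x_{k+2}.$$
They are bounded, by (3.2). Choose $k_0\ge2$ with $C2^{-k_0}\le\frac12$ and take the supremum over $k\ge k_0$. This gives $\mathcal K_k\le C2^k\bar I$ for $k\ge k_0$, and (4.4) extends the bound to all $k$.

Inserting it in (4.2) gives $\mathcal K_k\le\theta\mathcal K_{k-1}+C\bar I$, so $\mathcal K_k\le C\bar I$. Inserting this in (4.2) again gives
$$\mathcal K_k\le\theta\,\mathcal K_{k-1}+C(1+I_k^*+2^{-k}I).$$
Iterating this recursion proves the proposition. ∎

## 5. Proof of Theorem 1(a)

The total kinetic energy is infinite, and its divergence must cancel against the heat kernel in (3.1). As in [GM], the pinning is handled with Hardy's inequality,
$$\int_0^T\Big(\frac1{\sigma_t}\int_t^T\psi\Big)^2dt\le4\int_0^T\psi^2.$$

Choose a smooth $f\ge\frac12\operatorname{dist}(\cdot,y)^2$, with equality on a ball of fixed radius around $y$ and with derivatives bounded uniformly in $y$. Then
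$$f\le C\operatorname{dist}(\cdot,y)^2,\qquad|\nabla^2f-\mathrm{Id}|\le Cf,\qquad\big|f-\tfrac12|\nabla f|^2\big|\le Cf^3.\tag{5.1}$$
Put $f_t=f(X_t)$, $\lambda_t=f_t+\sigma_t$ and $\xi_t=-U_t^{-1}\nabla f(X_t)$.

**Step 1: distance to the endpoint.** Proposition 4.1 gives $\int_t^T\|u_s\|ds\le C\sqrt{\sigma_t\bar I}$. Embed $M$ in a Euclidean space and apply Itô's formula on $[t,T]$. For bounded $\mathcal F_t$-measurable $\zeta$ we get
$$\big\|\zeta\sqrt{f_t}\big\|\le C\sqrt{\sigma_t}\,\|\zeta\|+C\int_t^T\|\zeta u_s\|\,ds.\tag{5.2}$$
With $\zeta=1$, and since $f$ is bounded,
$$Ef_t+\|\lambda_t\|^2\le C\sigma_t\bar I.\tag{5.3}$$

**Step 2: a weighted estimate.** Let $t\le s$ with $s\in J_j$. Apply Proposition 4.1 to the positive cylinder function $F\lambda_t/\|\lambda_t\|$. The extra factor is $\mathcal F_t$-measurable, so the new measure has the same drift $u$ after time $t$. Also $\lambda_t\le C$ and $|D\lambda_t|^2\le C\sigma_t$. Together with (5.3), this gives
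$$\int_{J_{j+1}}\|\lambda_tu_r\|^2dr\le C\big(\sigma_t\bar I+\mathcal E_j(F)\big).$$
For $r\in J_{j+1}$, the identity $m_s=E_s[m_r-\int_s^r\kappa]$ gives
$$\|\lambda_tm_s\|\le\|\lambda_tu_r\|+C\|a_r\|+C\sqrt{\bar I}.$$
Define $\psi\ge0$ by $\psi(s)^2=\|a_s\|^2+\mathcal E_j(F)/\tau_j$ on $J_j$, so that $\int_0^T\psi^2\le CI$. Averaging the last display over $r$ yields
$$\|\lambda_tu_s\|\le C\sqrt{\bar I\sigma_t/\sigma_s}+C\psi(s)\qquad(t\le s<T).\tag{5.4}$$
Insert this in (5.2) with $\zeta=\lambda_t$. We get $\|\lambda_t\sqrt{f_t}\|\le C\sigma_t\sqrt{\bar I}+C\int_t^T\psi$. By Hardy's inequality, and by (5.4) with $s=t$,
$$\int_0^T\frac{Ef_t^3}{\sigma_t^2}\,dt+\int_0^T\|\lambda_tu_t\|^2dt\le C\bar I.\tag{5.5}$$

**Step 3: the velocity points at the endpoint.** We have $d\xi=-\nabla^2f\,db+O(1)dt$ and $\xi_T=0$. So by (5.1),
$$\xi_t=E_t\int_t^T\big(u_s+O(1+f_s|u_s|)\big)ds.$$
By Lemma 3.1, $E_t\int_t^Tu_s\,ds=\sigma_tm_t+E_t\int_t^T(a_s+\sigma_s\kappa_s)\,ds$. Hence
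$$\Big\|m_t-\frac{\xi_t}{\sigma_t}\Big\|\le\frac C{\sigma_t}\int_t^T\big(1+\|a_s\|+\|\lambda_su_s\|\big)ds.$$
Hardy's inequality and (5.5) give
$$\int_0^T\|u_t-\xi_t/\sigma_t\|^2dt\le C\bar I.\tag{5.6}$$

**Step 4: the entropy.** By (2.1),
$$-\log p_{\sigma_t}(X_t,y)\le C+f_t/\sigma_t+\tfrac d2\log\sigma_t.$$
Apply Itô's formula to the right side, insert the result in (3.1), and complete the square:
$$H_t\le C+E\int_0^t\Big(\frac12\Big|u-\frac\xi\sigma\Big|^2+\frac{f-\frac12|\nabla f|^2}{\sigma^2}+\frac{\Delta f-d}{2\sigma}\Big)ds.$$
By (5.1), (5.3), (5.5) and (5.6), this is at most $C\bar I$. Letting $t\uparrow T$ gives $H(\nu|P^{xy})\le C\bar I$. By the entropy inequality,
$$\operatorname{Ent}_\mu(F^2)=H(\nu|P^{xy})+E\log(1/\varrho)\le2H(\nu|P^{xy})+\log E^{xy}[1/\varrho]\le C\bar I.$$
For a general cylinder function, use homogeneity and approximate $|F|$ by $\sqrt{F^2+\epsilon}$. ∎

## 6. Proof of Theorem 1(b)

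Let $M$ be simply connected. Following Aida [A2], we combine (a) with a weak spectral gap property. We need that property with drift and uniformly in the endpoints, so we prove it. The input is the following result on short bridges.

**Fact** ([CLW2, Proposition 3.2 in the arXiv version], with time rescaled). *There are $r,c,C>0$ such that, for all small $\tau$, every Brownian bridge of duration $\tau$ between points at distance less than $r$ satisfies*
$$\operatorname{Var}F\le C\,E|DF|^2+Ce^{-c/\tau}\|F\|_\infty^2$$
*for all cylinder functions $F$.*

**Lemma 6.1.** *Let $P_n=P^{x_ny_n}$, and let $F_n$ be cylinder functions with $0\le F_n\le1$ and $E_{P_n}|DF_n|^2\to0$. Then $\operatorname{Var}_{P_n}F_n\to0$.*

*Proof.* Suppose not. Along a subsequence, $(x_n,y_n)\to(x,y)$ and the laws of $F_n$ converge to a law that is not a point mass. Choose a level that is not an atom of this law and has mass $\bar g\in(0,1)$ above it. Compose $F_n$ with smooth approximations of the step function at that level, sharpening them slowly with $n$. We may then also assume
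$$E_{P_n}F_n\to\bar g,\qquad E_{P_n}[F_n(1-F_n)]\to0.$$

Fix a large integer $\ell$, and put $s_i=iT/\ell$ and $\Sigma=(X_{s_1},\dots,X_{s_{\ell-1}})$. The densities $\pi_n$ of $\Sigma$ converge uniformly to the smooth positive density $\pi$ of $\Sigma$ under $P^{xy}$. Write $g_n(\Sigma)=E_{P_n}[F_n|\Sigma]$.

Let $Y$ be a smooth vector field on $M^{\ell-1}$ tangent to the $i$-th factor. Take $\varphi$ supported in $(s_{i-1},s_{i+1})$ with $\varphi(s_i)=1$. For $Y_j=\langle Y(\Sigma),U_{s_i}e_j\rangle$ we have
$$\sum_jD_{\varphi e_j}Y_j=\operatorname{div}Y(\Sigma)+\langle Y(\Sigma),U_{s_i}Q_{s_i}\rangle.$$
The variables $Q_{s_i}$, $\delta(\varphi e_j)$ and $|DF_n|$ are bounded in $L^2(P_n)$. So Lemma 2.1, with $Z=0$ and $\Phi=F_nY_j$, gives
$$\Big|\int g_n\pi_n\operatorname{div}Y\Big|\le C_\ell\|Y\|_{L^2}.$$
Thus $g_n\pi_n$ is bounded in $W^{1,2}(M^{\ell-1})$. By Rellich's theorem, a subsequence of $g_n$ converges almost everywhere to some $g\in W^{1,2}$, with $\int g\pi=\bar g$.

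Let $O_\ell\subset M^{\ell-1}$ be the open set of chains from $x$ to $y$ whose steps are all shorter than $r$. We have
$$g_n(1-g_n)=E_{P_n}[F_n(1-F_n)|\Sigma]+\operatorname{Var}_{P_n}(F_n|\Sigma).$$
Given $\Sigma$, the $\ell$ pieces of the path are independent bridges. Their gradients are projections of $DF_n$ on orthogonal subspaces. Tensorizing the Fact and letting $n\to\infty$ gives
$$g(1-g)\le\epsilon_\ell:=C\ell e^{-c\ell/T}\quad\text{a.e. on }O_\ell.$$
A Sobolev function on a connected open set cannot skip an interval of values. So on each component of $O_\ell$, either $g\le2\epsilon_\ell$ a.e. or $g\ge1-2\epsilon_\ell$ a.e.

Any two paths from $x$ to $y$ are homotopic, and a homotopy is uniformly continuous. Hence, for all large $\ell$, their chains lie in the same component of $O_\ell$. Apply this to two independent bridges. It follows that the largest component of $O_\ell$ has $\pi$-mass tending to $1$. Letting $\ell\to\infty$ forces $\bar g\in\{0,1\}$, a contradiction. ∎

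**Lemma 6.2.** *Lemma 6.1 holds with $\mu_n=\mu^{x_ny_n}$ in place of $P_n$.*

*Proof.* Write $\alpha$ as a finite sum of terms $\phi\,\mathrm dz$ with $\phi,z$ smooth, and suppress the sum. The Itô integral $\Gamma=\int_0^T\phi(t,X_t)\,dz(X_t)$ satisfies $|\Gamma-\log\varrho|\le C$. Its Riemann sums $\Gamma^\ell=\sum_j\phi_j(z_{j+1}-z_j)$, at the times $s_j=jT/\ell$, are cylinder functions converging to $\Gamma$ in probability. We have $D_h\Gamma^\ell=\sum_j\langle\vartheta_j,h_{s_j}\rangle$, where
$$\vartheta_j=U_{s_j}^{-1}\big[(z_{j+1}-z_j)\nabla\phi_j-(\phi_j-\phi_{j-1})\nabla z_j\big].$$
A partial sum of the $\vartheta_j$ consists of two stochastic integrals with bounded predictable integrands and one discrete covariation. All the processes involved have bounded diffusion coefficients and drift $O(1+|v|)$. By the Burkholder inequalities, the partial sums are bounded in $L^2(P^{xy})$. Hence $E^{xy}|D\Gamma^\ell|^2\le C$, uniformly in $\ell,x,y$.

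Suppose that $0\le F_n\le1$ and $E_{\mu_n}|DF_n|^2\to0$. Choose $R_n\to\infty$ with $e^{2R_n}E_{\mu_n}|DF_n|^2\to0$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\tilde F_n=F_n\,\chi(\Gamma^{\ell_n}/R_n)$. Each $|DF_n|$ is bounded, so for $\ell_n$ large enough
$$E_{P_n}|D\tilde F_n|^2\le Ce^{2R_n}E_{\mu_n}|DF_n|^2+CR_n^{-2}\to0,\qquad P_n(\tilde F_n\ne F_n)\to0.$$
Lemma 6.1 gives $\operatorname{Var}_{P_n}F_n\to0$. Finally,
$$\operatorname{Var}_{\mu_n}F_n\le\|\varrho\|_{L^2(P_n)}(\operatorname{Var}_{P_n}F_n)^{1/2}\to0.\qquad∎$$

*Proof of Theorem 1(b).* Suppose there is no Poincaré inequality uniform in $x,y$. Then there are $\mu_n$ and $F_n$ with mean $0$, variance $1$ and energy tending to $0$. By part (a), the $F_n^2$ are uniformly integrable. So along a subsequence, the laws of $F_n$ converge to a law of variance $1$. This contradicts Lemma 6.2 applied to $\frac12+\frac1\pi\arctan F_n$.

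Now combine the Poincaré inequality and part (a) with Rothaus's inequality [R],
$$\operatorname{Ent}(F^2)\le\operatorname{Ent}\big((F-EF)^2\big)+2\operatorname{Var}F.\qquad∎$$

**Example 6.3.** Take a smooth convex surface containing a flat cylindrical band. Let $Z=0$, and let $x=y$ lie on the middle circle $S$ of the band. For small $\epsilon$ put
$$F_n=\big(\epsilon-\sup_t\operatorname{dist}(X_t,S)\big)_+\,\mathbf 1\{X\text{ winds }n\text{ times around the band}\}.$$
This is $1$-Lipschitz for the uniform distance. So it lies in the closure of the cylinder functions, and $\mathcal E(F_n)\le T\mu(F_n>0)$. In the band, height and angle are independent, so $EF_n^2=c\,\mu(F_n>0)$ with $c$ independent of $n$. But
$$\operatorname{Ent}(F_n^2)\ge EF_n^2\,\log\frac1{\mu(F_n>0)},\qquad\mu(F_n>0)\to0.$$
Thus even Theorem 1(a) fails on this surface.

## 7. Loop groups: proof of Theorem 2

Notation is local to this section. Rescale the metric so that $T=1$. Let $\mathfrak k$ be the Lie algebra, $E=E_\mu$, and
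$$\beta=\int X^{-1}\circ dX,\qquad p=\beta_1,\qquad\Lambda^2=\int_0^1|\beta_t-tp|^2dt,\qquad V=1+|p|^2+\Lambda^2.$$
We use the following results of Gross [G1, G2].

**(G1)** The form $\mathcal G$ is closable, and $E[\partial_h\Phi]=E[\Phi\,\delta(h)]$ with $\delta(h)=\int\langle h',d\beta\rangle$. The variables $\beta_t$ and their gradients have all moments, and $\partial_h\beta_t=h_t+\int_0^t[d\beta,h]$.

**(G2)** $\operatorname{Ent}(F^2)\le C\,\mathcal G(F)+C\,E[VF^2]$.

**(G3)** If $F$ is in the domain of the closed form and $\mathcal G(F)=0$, then $F$ is constant.

To fix the form of the potential in (G2), we recall the argument. Write a free path ending near the identity as $Y_te^{tz}$, with $Y$ a loop. Wiener measure becomes $j(z)e^{-\langle z,p(Y)\rangle}\mu(dY)\,dz$, with $j$ smooth and positive. Apply the Gaussian logarithmic Sobolev inequality to $F(Y)\chi(z)j(z)^{-1/2}e^{\langle z,p(Y)\rangle/2}$, where $\chi$ is a cutoff, and use $|\partial p|^2\le CV$.

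Put $\|F\|_{\mathcal G}^2=EF^2+\mathcal G(F)$ and $\varphi_j(t)=\sqrt2\sin(\pi jt)/(\pi j)$. For any orthonormal basis $(e_i)$ of $\mathfrak k$, the paths $\varphi_je_i$ form an orthonormal basis of $\mathbb H_0$.

### Proof of (a)

**Step 1: control of $\Lambda$.** For $h=\varphi_je_i$, invariance of the metric gives $\partial_h\delta(h)=1$. So (G1) with $\Phi=F^2\delta(h)$ gives $E[F^2\delta(h)^2]\le4\|F\|_{\mathcal G}^2$. By Parseval's identity, $\Lambda^2=\sum_{i,j}(\pi j)^{-2}\delta(\varphi_je_i)^2$. Hence
$$E[F^2\Lambda^2]\le C\|F\|_{\mathcal G}^2.\tag{7.1}$$

**Step 2: control of $p$.** Choose $\psi\in C_c^\infty(0,1)$ with $\int\psi=0$ and $\int\psi^2=1$. Put $h_i=\psi e_i$ and $\eta=\int\psi\,d\beta$. Then $\eta$ and $\delta(h_i)$ are $O(\Lambda)$, and
$$\partial_{h_i}p=[\eta,e_i]=O(\Lambda),\qquad\partial_{h_i}\eta=\int\psi^2[d\beta,e_i]=[p,e_i]+O(\Lambda).$$
Let $\mathbf n=p/\sqrt{1+|p|^2}$ and $\Phi_i=\langle[\mathbf n,\eta],e_i\rangle=O(\Lambda)$. Since $\mathsf K$ is compact and simply connected, its Killing form is negative definite. Therefore
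$$\sum_i\partial_{h_i}\Phi_i=\operatorname{tr}(\mathrm{ad}_{\mathbf n}\mathrm{ad}_p)+O(\Lambda+\Lambda^2)\le-c|p|+C(1+\Lambda^2).$$
On the other hand, (G1) and (7.1) give
$$E\Big[F^2\sum_i\partial_{h_i}\Phi_i\Big]=\sum_iE\big[F^2\Phi_i\delta(h_i)-2F\Phi_i\,\partial_{h_i}F\big]\ge-C\|F\|_{\mathcal G}^2.$$
Combining these with (7.1),
$$E[F^2\sqrt V]\le C\|F\|_{\mathcal G}^2.\tag{7.2}$$

**Step 3: uniform integrability.** Let $\|F\|_{\mathcal G}=1$ and $F_R=F\chi(V/R)$, with $\chi$ the cutoff of Lemma 6.2. By (G1), $|\partial V|\le CV$, so $\|F_R\|_{\mathcal G}\le C$. Then (G2) gives $\operatorname{Ent}(F_R^2)\le C(1+R)$, while (7.2) gives $E[F^2-F_R^2]\le C/\sqrt R$.

Thus $\{F^2:\|F\|_{\mathcal G}=1\}$ is uniformly integrable. So for some $C_1$, all such $F$ satisfy
$$EF^2\le\tfrac14+C_1E|F|\le\tfrac12+C_1^2(E|F|)^2.$$
By homogeneity,
$$EF^2\le\mathcal G(F)+2C_1^2(E|F|)^2.$$
For a conservative irreducible symmetric Dirichlet form, such a defective Poincaré inequality implies the Poincaré inequality [W, Corollary 1.2]. Irreducibility is (G3). ∎

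### Proof of (b)

We use test functions concentrated near long closed geodesics. Choose $\omega\ne0$ in $\mathfrak k$ with $e^\omega=1$. For $\ell\in\mathbb N$, the law $\mu_\ell$ of $(X_te^{t\ell\omega})$ under $\mu$ has density
$$\varrho_\ell=\exp\big(\ell\langle\omega,p\rangle-\ell^2|\omega|^2/2\big),$$
by the Cameron–Martin formula for loops [MM]. Under $\mu_\ell$, the process $\hat\beta_t=\beta_t-t\ell\omega$ has the law that $\int_0^t\mathrm{Ad}(e^{-s\ell\omega})\,d\beta_s$ has under $\mu$.

Under $\mu$, $\beta$ is a Brownian motion plus a drift whose total variation has all moments (§2). So the moments of $\sup_t|\hat\beta_t|$ under $\mu_\ell$ are bounded in $\ell$.

Let $(e_i)$ diagonalize $\mathrm{ad}_\omega^2$. Enumerate as $h_1,h_2,\dots$ those $\varphi_je_i$ with $[\omega,e_i]\ne0$. Then $[\omega,h_k]=\lambda_kf_k$, where $\sum\lambda_k^2<\infty$ and the $f_k$ are uniformly bounded and orthonormal in $L^2([0,1];[\omega,\mathfrak k])$. Put
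$$z_k=\int\langle f_k,d\beta\rangle=\int\langle f_k,d\hat\beta\rangle.$$
Under $\mu_\ell$ these have moments bounded uniformly in $k$ and $\ell$. As $\ell\to\infty$, they converge in law to independent standard Gaussians. Indeed, their Brownian parts have exactly that law. Their drift parts vanish by the Riemann–Lebesgue lemma, because $\mathrm{ad}_\omega$ is invertible on $[\omega,\mathfrak k]$.

By (G1), the gradients in $\mathbb H_0$ are
$$\partial\log\varrho_\ell=-\ell\sum_k\lambda_kz_kh_k,\qquad\partial z_k=\ell\lambda_kh_k+O_k\big(1+\sup|\hat\beta|\big).$$
Let $\gamma$ be the standard Gaussian density. Take $\chi\in C_c^\infty(\mathbb R)$ with $\int\chi^2=1$, and put
$$F_\ell=\sqrt{\varrho_\ell}\,\prod_{k\le n}g(z_k),\qquad g=\chi/\sqrt\gamma.$$
By (G1) this lies in the domain of the closed form. Since $g'(z)-zg(z)/2=\chi'(z)/\sqrt{\gamma(z)}$, we obtain, as $\ell\to\infty$,
$$EF_\ell^2\to1,\qquad\ell^{-2}\mathcal G(F_\ell)\to\Big(\int\chi'^2\Big)\sum_{k\le n}\lambda_k^2+\frac14\sum_{k>n}\lambda_k^2.$$
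The last limit can be made arbitrarily small by taking $n$ large and $\chi$ spread out. On the other hand, $\log\varrho_\ell=\ell^2|\omega|^2/2+\ell\langle\omega,\hat\beta_1\rangle$, so
$$\ell^{-2}\operatorname{Ent}(F_\ell^2)\to|\omega|^2/2$$
for every choice of $n$ and $\chi$. An inequality as in (b) would extend to the closed form, and would contradict these limits. ∎

## References

[A1] S. Aida, Logarithmic Sobolev inequalities on loop spaces over compact Riemannian manifolds, in *Stochastic Analysis and Applications*, World Scientific, 1996, 1–19.

[A2] S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, *J. Funct. Anal.* 158 (1998).

[A3] S. Aida, Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds, *J. Funct. Anal.* 269 (2015); arXiv:1401.6739.

[A4] S. Aida, Asymptotics of lowlying Dirichlet eigenvalues of Witten Laplacians on domains in pinned path groups, arXiv:2512.09419.

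[Cl] J. M. C. Clark, A local characterization of reciprocal diffusions, in *Applied Stochastic Analysis*, 1991, 45–59.

[CL] G. Conforti, C. Léonard, Reciprocal classes of random walks on graphs, arXiv:1505.01323.

[CLW1] X. Chen, X.-M. Li, B. Wu, A Poincaré inequality on loop spaces, *J. Funct. Anal.* 259 (2010).

[CLW2] X. Chen, X.-M. Li, B. Wu, A concrete estimate for the weak Poincaré inequality on loop space, *Probab. Theory Related Fields* 151 (2011); arXiv:0910.4846.

[Co] G. Conforti, Fluctuations of bridges, reciprocal characteristics, and concentration of measure, arXiv:1602.07231.

[CR] G. Conforti, M. von Renesse, Couplings, gradient estimates and logarithmic Sobolev inequality for Langevin bridges, arXiv:1612.08546.

[D] B. Driver, A Cameron–Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold, *J. Funct. Anal.* 110 (1992).

[DL] B. Driver, T. Lohrenz, Logarithmic Sobolev inequalities for pinned loop groups, *J. Funct. Anal.* 140 (1996).

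[E1] A. Eberle, Absence of spectral gaps on a class of loop spaces, *J. Math. Pures Appl.* 81 (2002).

[E2] A. Eberle, Local spectral gaps on loop spaces, *J. Math. Pures Appl.* 82 (2003).

[F] H. Föllmer, Random fields and diffusion processes, Lecture Notes in Math. 1362, Springer, 1988.

[G1] L. Gross, Logarithmic Sobolev inequalities on loop groups, *J. Funct. Anal.* 102 (1991).

[G2] L. Gross, Uniqueness of ground states for Schrödinger operators over loop groups, *J. Funct. Anal.* 112 (1993).

[GM] F.-Z. Gong, Z.-M. Ma, The log-Sobolev inequality on loop space over a compact Riemannian manifold, *J. Funct. Anal.* 157 (1998).

[H] E. P. Hsu, *Stochastic Analysis on Manifolds*, AMS, 2002.

[LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[MM] M.-P. Malliavin, P. Malliavin, Integration on loop groups I, *J. Funct. Anal.* 93 (1990).

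[R] O. Rothaus, Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities, *J. Funct. Anal.* 64 (1985).

[RT] S. Rœlly, M. Thieullen, Duality formula for the bridges of a Brownian diffusion: application to gradient drifts, *Stochastic Process. Appl.* 115 (2005).

[W] F.-Y. Wang, Criteria of spectral gap for Markov operators, *J. Funct. Anal.* 266 (2014); arXiv:1305.4460.
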